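# Extension of forms by integration by parts, and symplectic varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Namikawa [Na 2] proved a Stability Theorem and a Local Torelli Theorem for symplectic varieties, together with an extension theorem for 2-forms. We give simpler proofs of these results. The main point is that the extension theorem follows, for forms of all degrees, from one integration by parts.

A *symplectic variety* $(Z,\omega)$ is a normal compact Kähler space $Z$ with a closed non-degenerate holomorphic 2-form $\omega$ on its regular locus $U$, which extends holomorphically to a resolution of $Z$. We put $\Sigma=Z\setminus U$. The following are Theorems 7 and 8 of [Na 2].

**Theorem 4 (Stability Theorem).** *Let $g:\mathcal Z\to\Delta$ be a projective flat family over a disc whose central fiber is a projective symplectic variety $(Z,\omega)$. After shrinking $\Delta$, the form $\omega$ extends to a relative holomorphic 2-form $\tilde\omega$ on the smooth locus of $g$, and each $(Z_t,\tilde\omega_t)$ is a symplectic variety.*

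Now let $Z$ be projective with $\operatorname{codim}\Sigma\ge4$. Let $\bar\pi:\mathcal Z\to S$ be its Kuranishi family, whose base is smooth by [Na 1, Theorem (2.5)]. Let $\pi:\mathcal U\to S$ be the restriction to the smooth locus of $\bar\pi$.

**Theorem 8 (Local Torelli Theorem).** *Suppose in addition that $Z$ is $\mathbf Q$-factorial of dimension $2l\ge4$, with $h^1(Z,\mathcal O_Z)=0$ and $h^0(U,\Omega^2_U)=1$. Put $H=H^2(U,\mathbf C)$.*

(1) *The $\mathcal O_S$-module $R^2\pi_*(\pi^{-1}\mathcal O_S)$ is free of finite rank. The image $\mathcal H$ of $R^2\bar\pi_*\mathbf C$ in it is a local system with stalks $H^2(U_s,\mathbf C)$.*

(2) *Restriction identifies $H^2(Z,\mathbf C)$ with $H$. Let $\nu:\tilde Z\to Z$ be a resolution, and scale $\omega$ so that $\int_{\tilde Z}(\omega\bar\omega)^l=1$. The quadratic form*
$$q_Z(a)=\frac l2\int_{\tilde Z}(\omega\bar\omega)^{l-1}(\nu^*a)^2+(1-l)\int_{\tilde Z}\omega^l\bar\omega^{l-1}\nu^*a\cdot\int_{\tilde Z}\omega^{l-1}\bar\omega^l\nu^*a$$
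*on $H$ does not depend on $\nu$.*

(3) *There is a trivialization $\mathcal H\cong H\times S$, and the resulting period map is a local isomorphism from $S$ to*
$$\mathcal D=\{[a]\in\mathbf P(H)\ ;\ q_Z(a)=0,\ q_Z(a+\bar a)>0\}.$$

Both proofs use the next theorem. Theorem 4 of [Na 2] is the case where $p=2$ and $X$ is Gorenstein and open in an algebraic variety.

**Theorem 3 (Extension Theorem).** *Let $X$ be a normal complex space with rational singularities, $j:U\to X$ the inclusion of its regular locus, and $f:Y\to X$ a resolution. Then $f_*\Omega^p_Y=j_*\Omega^p_U$ for every $p$.*

Forms of degree at most $\operatorname{codim}\operatorname{Sing}X-2$ were extended by van Straten–Steenbrink [S-S] (isolated singularities) and Flenner [Fl]. Namikawa first obtains logarithmic poles from vanishing theorems and relative duality, and then removes them by mixed Hodge theory. Greb, Kebekus, Kovács and Peternell [GKKP] treat klt varieties by the minimal model program. Theorem 3 as stated is due to Kebekus and Schnell [K-S]. Their proof, like that of Park's generalization [Pa], uses Saito's Hodge modules and the Decomposition Theorem. They raise the question of an analytic proof.

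The proof below uses a projective resolution, Stokes' theorem and the Cauchy–Schwarz inequality. Apart from the standard case of top degree, it involves no cohomology, and it needs no logarithmic forms or hyperplane sections. We know of no earlier proof of this kind, but two ideas in it are borrowed. Kebekus and Schnell discovered that a form $\alpha$ is controlled by $d\alpha$ and by its products with Kähler differentials, so that one can descend in degree. The weighted estimate is of the kind used by Donnelly–Fefferman [D-F] and in the Skoda–El Mir extension theorem for positive currents (cf. [Si]).

For the two applications we keep the outline of [Na 2] and of Beauville [Be 1]. The dimension count in Theorem 4 and the use of purity in Lemma 5 are Namikawa's. His multiple induction over infinitesimal neighborhoods is replaced by ordinary base change and the classical semicontinuity argument for Hodge numbers. We also do not need the nearby fibers to be Kähler. Other treatments of local Torelli are in [Ki] and, for locally trivial deformations, in [B-L].

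Theorem 3 is proved in §1, and Theorems 4 and 8 in §2. No result of [Na 2], [Fl], [GKKP] or [K-S] is used.

**Notation.** We work in the analytic category. The fibers of $\mathcal Z$ and $\mathcal U$ over $s$ are $Z_s$ and $U_s$; by flatness, $U_s$ is the regular locus of $Z_s$. The residue field at $s$ is $k(s)$. The base of a family is shrunk around $0$ whenever necessary.

## §1. Extension of forms on rational singularities

**Lemma 1.** *Let $x$ be a point of a normal complex space $X$ of dimension $n$. Shrink $X$ around $x$ and embed it as a closed subspace of an open set $B\subset\mathbf C^N$, with coordinates $z_1,\dots,z_N$. If $X$ is small enough, there are a resolution $f:Y\to X$, a nowhere dense analytic set $E\supset f^{-1}(\operatorname{Sing}X)$, a Kähler form $\kappa$ on $Y$, and a smooth function $\varphi\le0$ on $Y\setminus E$ such that*

(i) *$i\partial\bar\partial\varphi=\kappa$ on $Y\setminus E$;*

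(ii) *$\varphi$ tends to $-\infty$ at every point of $E$;*

(iii) *$e^{-\varphi}$ is locally integrable on $Y$.*

*Proof.* By Hironaka's theorem, $X$ is resolved near $x$ by blowing up an ideal $(g_0,\dots,g_r)$. Thus $Y$ is a submanifold of $B\times\mathbf P^r$. Let $E\subset Y$ be the common zero set of the $g_m$. Outside $E$, the projection to $\mathbf P^r$ is $[g_0:\dots:g_r]$. For constants $\delta>0$ and $C$, put
$$\varphi=\delta\Big(|z|^2+\log\sum_m|g_m|^2\Big)-C.$$
Then (i) holds, where $\kappa$ is the restriction of $\delta$ times the sum of the Euclidean and Fubini–Study forms. Property (ii) is clear.

Near any given point of a manifold, $|g|^{-2\delta}$ is integrable for a holomorphic function $g\not\equiv0$ and small $\delta$. Since $f$ is proper, one $\delta$ gives (iii) over a neighborhood of $x$. Over a smaller neighborhood, a large $C$ gives $\varphi\le0$. Q.E.D.

**Proposition 2.** *In the situation of Lemma 1, let $\alpha$ be a holomorphic $p$-form on $Y\setminus E$, with $p<n$. If $d\alpha$ and $dz_1\wedge\alpha,\dots,dz_N\wedge\alpha$ extend holomorphically to $Y$, then so does $\alpha$.*

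*Proof.* For $(m,0)$-forms $a$ and $b$, put
$$\{a,b\}=i^{m^2}a\wedge\bar b\wedge\kappa^{n-m},\qquad |a|^2=\{a,a\}.$$
Up to a positive constant, $\{a,b\}$ is the pointwise Hermitian product of $a$ and $b$ times the volume form of $\kappa$. A locally square integrable holomorphic function extends across a nowhere dense analytic set. So it suffices to show that $|\alpha|^2$ is locally integrable on $Y$.

(a) Let $\gamma$ be a smooth $(p,0)$-form with compact support in $Y\setminus E$. The form
$$\Psi=i^{(p+1)^2}\,\gamma\wedge\bar\partial\varphi\wedge\bar\alpha\wedge\kappa^{n-p-1}$$
has type $(n-1,n)$, so $d\Psi=\partial\Psi$. We have $\partial\bar\alpha=0$, $\partial\kappa=0$ and $(-1)^pi^{(p+1)^2}=i\cdot i^{p^2}$. Hence (i) gives $d\Psi=\{\partial\gamma,\partial\varphi\wedge\alpha\}+\{\gamma,\alpha\}$. By Stokes' theorem,
$$\int\{\gamma,\alpha\}+\int\{\partial\gamma,\partial\varphi\wedge\alpha\}=0.\tag{$*$}$$

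(b) Let $\rho$ be a real smooth function with compact support in $B$, pulled back to $Y$. Put
$$\beta=\rho\,\partial\varphi\wedge\alpha,\qquad \eta=2\,\partial\rho\wedge\alpha+\rho\,d\alpha=2\sum_m\frac{\partial\rho}{\partial z_m}\,dz_m\wedge\alpha+\rho\,d\alpha.$$
By hypothesis $\eta$ extends smoothly to all of $Y$. Its support is compact because $f$ is proper.

Choose a smooth non-decreasing function $\chi:\mathbf R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For an integer $k>0$, put
$$\chi_k=\chi(\varphi+k),\qquad v=\chi_k\cdot(1+e^\varphi).$$
Let $v'$ be the derivative of $v$ as a function of $\varphi$. Since $\varphi\le0$ and $\chi'\ge0$,
$$\chi_k\le v\le2\chi_k,\qquad v'\ge\chi_ke^\varphi.$$

By (ii), the form $\gamma=v\rho^2\alpha$ has compact support in $Y\setminus E$. As $\partial\gamma=\rho\,(v'\beta+v\eta)$, the identity $(*)$ reads
$$\int v\rho^2|\alpha|^2+\int v'|\beta|^2=-\int v\{\eta,\beta\}.$$
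By the Cauchy–Schwarz inequality we have, pointwise,
$$v\,\big|\{\eta,\beta\}\big|\le\chi_k\big(e^\varphi|\beta|^2+e^{-\varphi}|\eta|^2\big)\le v'|\beta|^2+e^{-\varphi}|\eta|^2.$$
The finite term $\int v'|\beta|^2$ cancels, and we obtain
$$\int\chi_k\,\rho^2|\alpha|^2\le\int_Ye^{-\varphi}|\eta|^2.$$

The right side is independent of $k$, and is finite by (iii). Letting $k\to\infty$ gives $\int\rho^2|\alpha|^2<\infty$. We may take $\rho=1$ near any given point of $B$, so $|\alpha|^2$ is locally integrable. Q.E.D.

**Theorem 3.** *If $X$ is a normal complex space with rational singularities and $f:Y\to X$ is a resolution, then $f_*\Omega^p_Y=j_*\Omega^p_U$ for every $p$.*

*Proof.* The statement is local on $X$. It does not depend on the resolution, since two resolutions are dominated by a third and a proper modification of a manifold does not change its holomorphic forms. So we may use the resolution of Lemma 1.

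We show by descending induction on $p$ that every holomorphic $p$-form $\alpha$ on $U$ extends to $Y$. For $p=n$ this is the standard property $f_*\omega_Y=\omega_X=j_*\Omega^n_U$ of rational singularities (cf. [Ko-Mo 2, §5.1]). For $p<n$, the forms $d\alpha$ and $dz_m\wedge\alpha$ are holomorphic $(p+1)$-forms on $U$, so they extend. By Proposition 2, $\alpha$ extends. Q.E.D.

**Remark.** The same induction gives the criterion of [K-S, Theorem 1.1]: without any rationality assumption, $\alpha$ extends as soon as all the $n$-forms $\alpha\wedge dz_I$ and $d\alpha\wedge dz_J$ extend. Indeed, this condition passes from $\alpha$ to $d\alpha$ and to each $dz_m\wedge\alpha$.

## §2. Deformations of symplectic varieties

A symplectic variety has rational Gorenstein singularities [Be 2, Proposition 1.3]. If $W$ is a projective variety with rational singularities and $\tilde W$ is a projective resolution, then Theorem 3 and Hodge symmetry give
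$$h^0(W_{\rm reg},\Omega^p)=h^0(\tilde W,\Omega^p)=h^p(\tilde W,\mathcal O)=h^p(W,\mathcal O).\tag{$**$}$$

We use two standard facts on projective flat families. The set of points whose fibers have rational Gorenstein singularities is open [El]. On this set the numbers $h^p(Z_t,\mathcal O)$ are locally constant, since rational singularities are Du Bois ([Kov], [D-J]). Both facts apply over a disc, because the family is locally pulled back from a Hilbert scheme.

**Theorem 4.** *In a projective flat deformation $g:\mathcal Z\to\Delta$ of a projective symplectic variety $(Z,\omega)$, the form $\omega$ extends to a relative 2-form which makes every nearby fiber a symplectic variety.*

*Proof.* We may assume that all fibers have rational Gorenstein singularities and that $r=h^2(Z_t,\mathcal O)$ is constant. In particular $\mathcal Z$ is normal and Gorenstein. Let $j:\mathcal U\to\mathcal Z$ be the inclusion of the smooth locus of $g$.

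The sheaf $j_*\Omega^2_{\mathcal U/\Delta}$ is the double dual of $\Omega^2_{\mathcal Z/\Delta}$. So $M=g_*j_*\Omega^2_{\mathcal U/\Delta}$ is coherent and torsion free, hence free near $0$. A relative form vanishing on $U$ is divisible by $t$, so restriction gives an injection
$$M\otimes k(0)\to H^0(U,\Omega^2_U).$$
The target has dimension $r$ by $(**)$.

Take a projective resolution $\mu:\mathcal Y\to\mathcal Z$. For small $t\ne0$, the fiber $Y_t$ is a resolution of $Z_t$, so $h^0(Y_t,\Omega^2)=r$. Thus, over the punctured disc, $(g\mu)_*\Omega^2_{\mathcal Y/\Delta}$ is a subsheaf of $M$ of rank $r$. The injection is therefore bijective, and $\omega$ lifts to a section $\tilde\omega$ of $M$.

Let $\dim Z=2l$. Then $\tilde\omega^l$ is a section of the line bundle $\omega_{\mathcal Z/\Delta}$. It has no zero on $U$, hence none on $Z$, as $\operatorname{codim}\Sigma\ge2$. By properness it has no zero on nearby fibers, so $\tilde\omega_t$ is non-degenerate. By Theorem 3, $\tilde\omega_t$ extends to a projective resolution of $Z_t$, and in particular it is closed. Q.E.D.

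From now on $Z$ satisfies the hypotheses of Theorem 8.

**Lemma 5.** (1) *Let $W$ be a compact normal complex space. Let $\nu:\tilde W\to W$ be a projective resolution which is an isomorphism over $W_{\rm reg}$ and has a simple normal crossing exceptional divisor $E=\bigcup E_m$. Let $a\in H^2(W,\mathbf C)$, and let $\sigma$ be a closed holomorphic 2-form on $\tilde W$. If $a=[\sigma]$ on $W_{\rm reg}$, then $\nu^*a=[\sigma]$.*

(2) *The restriction $H^2(Z,\mathbf C)\to H^2(U,\mathbf C)$ is bijective.*

*Proof.* (1) The class $\nu^*a-[\sigma]$ vanishes off $E$, so it equals $\sum c_m[E_m]$ with $c_m\in\mathbf C$. It has degree zero on every curve contracted by $\nu$. By the negativity lemma, an exceptional real divisor with this property is zero ([Ko-Mo 2, Lemma 3.39]; see [Wa] for complex spaces). Apply this to the real and imaginary parts.

(2) Take such a resolution of $Z$. Since $R^1\nu_*\mathcal O=0$, the exponential sequence gives $R^1\nu_*\mathbf C=0$. Hence
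$$0\to H^2(Z,\mathbf C)\to H^2(\tilde Z,\mathbf C)\to H^0(Z,R^2\nu_*\mathbf C)$$
is exact. Injectivity now follows from (1) with $\sigma=0$.

For a $\mathbf Q$-factorial projective variety with rational singularities, the image of the last map is spanned by the images of the $[E_m]$ [Ko-Mo 1, (12.1.6)]. So $H^2(Z,\mathbf C)$ and $H^2(\tilde Z,\mathbf C)$ have the same image in $H^2(U,\mathbf C)$.

In the mixed Hodge structure of $H^2(U,\mathbf C)$ this image is $W_2$, and $F^2=H^0(\tilde Z,\Omega^2(\log E))$ [De, §3.2]. By Theorem 3 these logarithmic forms are holomorphic, so $F^2\subset W_2$. The quotient $H^2(U,\mathbf C)/W_2$ thus has weights $\ge3$ and $F^2=0$. By Hodge symmetry it is zero. Q.E.D.

We turn to the Kuranishi family, and take $S$ to be a small polydisc. Then $\mathcal Z$ and all $Z_s$ are normal and Gorenstein, and $A=\mathcal Z\setminus\mathcal U$ has codimension $\ge4$ in every fiber. Put
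$$\mathcal E^{p,q}=R^q\pi_*\Omega^p_{\mathcal U/S},\qquad h^{p,q}(s)=h^q(U_s,\Omega^p_{U_s}).$$
Although $\pi$ is not proper, the usual base change theorems hold in low degrees.

**Lemma 6.** *Let $q\le2$. Then $\mathcal E^{p,q}$ is coherent, and $h^{p,q}(s)$ is upper semicontinuous and at least the rank of $\mathcal E^{p,q}$. If $h^{p,q}(s)$ is constant, then $\mathcal E^{p,q}$ is locally free and $\mathcal E^{p,q}\otimes k(s)\cong H^q(U_s,\Omega^p_{U_s})$.*

*Proof.* Let $G$ be the dual of $\Omega^p_{\mathcal Z/S}$, and put $L=R\mathcal Hom(G,\mathcal O_{\mathcal Z})$. Then $L|_{\mathcal U}=\Omega^p_{\mathcal U/S}$. Locally, $L$ is a complex of finite free $\mathcal O_{\mathcal Z}$-modules in degrees $\ge0$.

Since $\mathcal O_{\mathcal Z}$ has depth $\ge4$ along $A$, the local cohomology sheaves of $L$ along $A$ vanish in degrees $\le3$. Hence $R^q\bar\pi_*L=\mathcal E^{p,q}$ for $q\le2$. By flatness, $L\otimes^{\mathbf L}k(s)$ is locally a complex of the same kind on $Z_s$. The same argument, with the projection formula, gives
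$$H^q\big(R\bar\pi_*L\otimes^{\mathbf L}k(s)\big)=H^q(U_s,\Omega^p_{U_s})\qquad(q\le2).$$

By Grauert's theorem, $R\bar\pi_*L$ has coherent cohomology. Truncating it above degree $\dim S+2$ changes none of the groups just computed. As $S$ is smooth, the truncation is locally a finite complex of finite free $\mathcal O_S$-modules. For such a complex the assertions are the standard semicontinuity and base change statements. Q.E.D.

By Lemma 5 we identify $H=H^2(U,\mathbf C)$ with $H^2(Z,\mathbf C)=(R^2\bar\pi_*\mathbf C)_0$, and so regard its elements as classes on $\mathcal Z$. Put $b=\dim H$. We use Ohsawa's theorem [Oh, Theorem 1]: on the regular locus of a compact Kähler space whose singular locus has codimension $c$, the Hodge spectral sequence degenerates at $E_1$ in total degrees $<c-1$. In particular,
$$b=\sum_{p+q=2}h^{p,q}(0).$$

Let $V=R^2\pi_*(\pi^{-1}\mathcal O_S)$, with the filtration $F$ given by the spectral sequence
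$$E_1^{p,q}=\mathcal E^{p,q}\Rightarrow R^{p+q}\pi_*(\pi^{-1}\mathcal O_S).$$

**Proposition 7.** *The natural map $\lambda:H\otimes\mathcal O_S\to V$ is an isomorphism. We have $Gr^p_FV=\mathcal E^{p,2-p}$, and these sheaves are free and commute with restriction to fibers. The restriction $H\to H^2(U_s,\mathbf C)$ is bijective for every $s$.*

*Proof.* (a) By depth, $h^{0,1}(0)=h^1(Z,\mathcal O_Z)=0$. By $(**)$, $h^{1,0}(0)=0$. Lemma 6 shows that the terms of total degree one vanish, both in the relative spectral sequence and in that of each fiber. Therefore
$$Gr^p_FV\subset\mathcal E^{p,2-p},\qquad Gr^p_FH^2(U_s,\mathbf C)\subset H^{2-p}(U_s,\Omega^p_{U_s}).$$
The differentials are $\mathcal O_S$-linear, and only the rows $q\le2$ enter the computation of $V$. Hence $V$ and the $F^pV$ are coherent.

(b) The restriction of $\pi^{-1}\mathcal O_S$ to the subset $U\subset\mathcal U$ is the constant sheaf with stalk $\mathcal O_{S,0}$. This gives a map
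$$V_0\to H^2(U,\mathcal O_{S,0})=H\otimes\mathcal O_{S,0},$$
which is a left inverse of $\lambda_0$. So, for $s$ near $0$,
$$b\le\operatorname{rank}V\le\sum_{p+q=2}\operatorname{rank}\mathcal E^{p,q}\le\sum_{p+q=2}h^{p,q}(s)\le\sum_{p+q=2}h^{p,q}(0)=b.$$
Thus each $h^{p,2-p}(s)$ is constant. By Lemma 6, the $\mathcal E^{p,2-p}$ are free and commute with restriction to fibers. By (a), $V$ is torsion free. A complement of the image of $\lambda_0$ is then torsion free of rank zero, so it vanishes. By coherence, $\lambda$ is an isomorphism near $0$.

(c) Suppose that $F^pV\otimes k(0)\to F^pH$ is bijective, as is true for $p=0$ by (b). By Ohsawa's theorem, $F^pH$ maps onto $H^{2-p}(U,\Omega^p_U)=\mathcal E^{p,2-p}\otimes k(0)$. By Nakayama's lemma, $F^pV\to\mathcal E^{p,2-p}$ is surjective. It splits, and taking kernels gives the supposition for $p+1$. Hence $Gr^p_FV=\mathcal E^{p,2-p}$ for all $p$.

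Finally, $H=V\otimes k(s)\to H^2(U_s,\mathbf C)$ respects the filtrations. The composites
$$Gr^p_FV\otimes k(s)\to Gr^p_FH^2(U_s,\mathbf C)\subset H^{2-p}(U_s,\Omega^p_{U_s})$$
are bijective, so this map is bijective too. Q.E.D.

**Theorem 8.** *The assertions* (1), (2), (3) *stated in the Introduction hold for $Z$.*

*Proof of (1).* By Proposition 7, $V=H\otimes\mathcal O_S$ is free and $\mathcal H$ contains $H\otimes1$. The coordinate vector fields of $S$ act on $\pi^{-1}\mathcal O_S$ and kill the constants. So they act on $V$ and kill $\mathcal H$. On $H\otimes\mathcal O_S$ this action is differentiation of the second factor. Hence $\mathcal H=H\otimes1$, and its stalk at $s$ is $H^2(U_s,\mathbf C)$ by Proposition 7. This also gives the trivialization in (3).

*Proof of (2).* The first statement is Lemma 5(2). The integrals do not change on passing to a higher resolution, and any two resolutions are dominated by a third.

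*Proof of (3).* By Proposition 7, $F^2V=\pi_*\Omega^2_{\mathcal U/S}$ is a line subbundle of $H\otimes\mathcal O_S$. Choose a generator extending $\omega$. It is a family of closed 2-forms $\omega_s$ on the $U_s$, and their classes define a holomorphic map $a:S\to H$. The period map is $P(s)=[a(s)]$.

(a) *$P$ is an immersion at $0$, and $\dim S=b-2$.* The depth argument of Lemma 6 gives
$$T_0S=\operatorname{Ext}^1(\Omega^1_Z,\mathcal O_Z)=H^1(U,\Theta_U).$$
Contraction with $\omega$ identifies this space with $H^1(U,\Omega^1_U)$. By depth and $(**)$ we have $h^{0,2}(0)=h^{2,0}(0)=1$, so its dimension is $b-2$.

By Griffiths' formula, the derivative of $a$ along $\xi\in T_0S$ lies in $F^1H$, and its image in $F^1H/F^2H=H^1(U,\Omega^1_U)$ is, up to sign, the contraction of $\xi$ with $\omega$. This formula is a Čech computation which does not require properness ([K-O], [Ki, Chapter 1]). Hence $dP_0$ is injective.

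(b) Let $c\in H$ be the complex conjugate of $a(0)$. By Lemma 5(1), $\nu^*a(0)=[\omega]$ and $\nu^*c=[\bar\omega]$.

**Claim.** $\int_Za(s)^{l+1}c^{l-1}=0$ *for all $s$.*

*Proof.* The left side is holomorphic in $s$. So we may restrict the family to a linear disc $\Delta\subset S$ through $0$, and consider only small $t\ne0$ in $\Delta$.

Such a fiber $Z_t$ has rational singularities. As the family need not be algebraic, we recall Elkik's argument. Take a projective resolution $\mu:\mathcal Y\to\mathcal Z_\Delta$ on which the strict transform $Z'$ of $Z$ is smooth. By Grauert–Riemenschneider vanishing, $R^1\mu_*\omega_{\mathcal Y}=0$, so the residue map $\mu_*\omega_{\mathcal Y}(Z')\to\mu_*\omega_{Z'}=\omega_Z$ is surjective. If $\theta$ lifts a local generator of $\omega_Z$, then $t\theta$ generates $\omega_{\mathcal Z_\Delta}$ and is holomorphic on $\mathcal Y$. For small $t\neq0$, adjunction now shows that local generators of $\omega_{Z_t}$ extend to the resolution $Y_t$. Since $Z_t$ is Gorenstein, its singularities are rational.

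By Theorem 3, $\omega_t$ extends to a closed holomorphic form $\sigma$ on a resolution of $Z_t$ as in Lemma 5(1). By that lemma, $a(t)|_{Z_t}$ pulls back to $[\sigma]$. Since $\sigma^{l+1}=0$, the class $a(t)^{l+1}c^{l-1}$ has integral zero over $Z_t$. The fibers $Z_t$ and $Z$ are homologous in $\mathcal Z_\Delta$, and the Claim follows.

(c) We finish with Beauville's computation. Write
$$\nu^*a(s)=x\omega+w+y\bar\omega,$$
with $x,y\in\mathbf C$ and $w\in H^{1,1}(\tilde Z)$. Comparing types, we find
$$q_Z(a(s))=xy+\frac l2\int_{\tilde Z}(\omega\bar\omega)^{l-1}w^2,\qquad \int_Za(s)^{l+1}c^{l-1}=(l+1)\,x^{l-1}q_Z(a(s)).$$
Since $x=1$ at $s=0$, the Claim gives $q_Z(a(s))=0$ near $0$.

The first formula holds for every class in $H$. In particular $q_Z(a(0)+yc)=y$. Taking $y=1$ and using continuity, we get $q_Z(a(s)+\overline{a(s)})>0$ near $0$, so $P$ maps $S$ into $\mathcal D$. The same identity shows that $\mathcal D$ is smooth of dimension $b-2$ at $P(0)$. By (a), $P$ is a local isomorphism. Q.E.D.
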